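\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\usepackage[only,llbracket,rrbracket]{stmaryrd}
\usepackage{hyperref}

\newcommand{\bq}{\mathbb{Q}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\BN}[1]{\llbracket #1 \rrbracket}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Wr}{\mathrm{Wr}}
\newcommand{\Sq}{\mathrm{Sq}}
\def\co{\colon\thinspace}
\DeclareMathOperator{\Kh}{Kh}
\DeclareMathOperator{\CKh}{CKh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\cone}{cone}

\newtheorem{Thm}{Theorem}[section]
\newtheorem*{Thm*}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

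\begin{document}
\title[Rational Khovanov homology and mutation]{Rational Khovanov homology is not invariant under component-preserving mutation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Component-preserving Conway mutation does not change Khovanov homology over $\bz/2\bz$, nor reduced Khovanov homology over any field. We show that it can change the unreduced rational Khovanov homology of a link. The proof has two parts. First, invariance of the homology groups would force invariance of much of their module structure over the basepoint algebra. Second, we construct a tangle whose module structure is not invariant.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Suppose that a sphere meets a link $L\subset S^3$ transversely in four points. It cuts $L$ into two tangles, and a \emph{mutant} of $L$ is formed by giving one of them a half-turn before gluing it back. The mutation is \emph{component-preserving} if any two of the four open strands lie on a common component of the mutant exactly when they do in $L$.

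The Jones polynomial is blind to mutation. Wehrli found mutant links with different Khovanov homology \cite{Wehrli03}, but his mutation moves a connected summand from one component to another. In 2005 Bar-Natan outlined an argument that Khovanov homology is invariant under component-preserving mutation \cite{BNmut}. The argument had gaps, and the statement has since been established in several important cases. Here we show that it is false for ordinary Khovanov homology over $\bq$.

Call a four-ended tangle \emph{horizontal} if one strand joins its two upper ends and the other joins its two lower ends. Closed components are allowed. Write $\overline T$ for the mirror image of $T$ in the complementary ball. Write $\mu T$ for $T$ rotated about the vertical axis of the page, with all orientations reversed. If $T$ is horizontal, then replacing $T$ by $\mu T$ is always component-preserving.

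\begin{Thm}\label{thm:main}
There is a horizontal tangle $T$ such that
\[
\Kh(\overline T\cup T;\bq)\not\cong\Kh(\overline T\cup\mu T;\bq)
\]
as bigraded vector spaces.
\end{Thm}

The difference is not an artifact of orientations. Both links are amphichiral, so both homologies are symmetric about the origin, and no overall shift can identify them.

\begin{Cor}
The formal brackets $\BN{T}$ and $\BN{\mu T}$ are not homotopy equivalent over $\bq$. For all but finitely many primes $p$, Khovanov homology over $\bz/p\bz$ is not invariant under component-preserving mutation.
\end{Cor}

The second statement follows from the universal coefficient theorem.

In characteristic two, Bar-Natan's argument was completed by Wehrli \cite{Wehrli10}, and other proofs were found by Bloom \cite{Bloom} and Lambert-Cole \cite{LC}. Saltz \cite{Saltz} studied the question for strong Khovanov-Floer theories by way of the formal bracket and its basepoint actions. These are our tools as well. The closest earlier work is that of Kotelskiy, Watson, and Zibrowius. They classified the brackets of four-ended tangles by immersed curves and showed that mutation can only change the signs of local systems \cite{KWZ19}. They recently proved that \emph{reduced} Khovanov homology over any field is invariant under component-preserving mutation, provided that the basepoint is on a component which meets the sphere \cite{KWZ26}. So the two links of Theorem \ref{thm:main} have the same reduced homology at such basepoints, and the word ``reduced'' cannot be removed from that result. Some operations on Khovanov homology are known to distinguish mutants \cite{Sano}. Theorem \ref{thm:main} concerns the groups themselves.

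The theorem has two limitations. Its proof is by contradiction and does not single out a pair of diagrams. It also uses closed components in an essential way, so it does not settle the case of knots.

\subsection{The shape of the argument}

Infinite twisting turns algebraic operations on Khovanov complexes into limits of operations on links \cite{Roz,Willis}. In Sections \ref{sec:wires} and \ref{sec:admissible} we show that these operations are very expressive. If Theorem \ref{thm:main} were false, then mutation would preserve the rank of every multihomogeneous matrix of basepoint maps. One ingredient is the relation between extreme Khovanov homology and independence complexes found by Gonz\'alez-Meneses, Manch\'on, and Silvero \cite{GMS}.

In Section \ref{sec:loop} we use basepoint maps to carry a summand of the bracket once around a closed component. The summand returns with a unipotent monodromy $1+\vartheta$, reminiscent of Sarkar's basepoint-moving map in link Floer homology \cite{Sarkar}. In Section \ref{sec:odd} we write down a $5\times5$ matrix in $\vartheta$ and basepoint maps, and check by hand that its cone is changed by mutation.

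\section{The bracket of a four-ended tangle}\label{sec:bracket}

From now on all coefficients are rational. We use Bar-Natan's dotted cobordisms \cite{BN05} for the Frobenius algebra $A=\bq[X]$ over $\bq[t]$, where $t=X^2$. Setting $t=0$ gives the Khovanov complex $\CKh$. We often identify a tangle with its bracket.

Complexes have a homological \emph{degree} and a \emph{weight}. The weight is $-\frac12$ times the quantum grading, so a dot has weight one. All maps are homogeneous, and we omit the shifts which make them so. Write $\Po(C)$ for the Poincar\'e series of $H(C)$, with $h$ recording degree and $q$ recording weight. Write $\Hom(U,V)$ for the complex of morphisms of all bidegrees and $\Hom^i(U,V)$ for its homology in degree $i$. The Koszul complex on central elements $c_1,\dots,c_r$ is $\Kos(c_1,\dots,c_r)$, and it lies in degrees $[-r,0]$.

Number the ends of a tangle clockwise from the upper left, and let $X_i$ be the dot at the end $i$. Let $I$ be the pair of horizontal arcs and $E$ the pair of vertical arcs. Let $S$ denote either saddle between them. Put
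\[
x=X_1-X_2,\qquad y=X_1+X_3=S^2,\qquad z=X_1-X_4 .
\]
Then $x$ vanishes on $I$ and $z$ vanishes on $E$. By \cite[Theorem 1.1]{KWZ19}, the algebra $B=\End(I\oplus E)$ is the path algebra on the two saddles, the loop $z$ at $I$, and the loop $x$ at $E$, modulo all products of a loop with a saddle. Its center is $Z=\bq[x,y,z]/(xy,yz,zx)$. After delooping, $\BN{T}$ is a complex over $B$.

The rotation $\mu$ reflects every resolution from left to right. So $\BN{\mu T}\cong\mu\BN{T}$, where $\mu$ now denotes the automorphism of $B$ which negates $x$ and fixes $S$ and $z$. It fixes $t=(x^2+y^2+z^2)/4$.

\begin{Def}
A \emph{band} is a complex over $B$ whose generators are arranged in a cycle. Neighboring generators are joined by an arrow, in either direction. The labels are nonzero multiples of positive powers, alternately of $S$ and of a loop, and the resulting cyclic word is not a proper power. The band is \emph{odd} if the exponents of $x$ have odd sum.
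\end{Def}

After rescaling generators, all coefficients are $1$ except for one, the monodromy $\lambda$. More generally one may replace $\lambda$ by a finite-dimensional $\bq[\lambda^{\pm1}]$-module $V$. Write $\gamma_w(V)$ for the resulting complex with word $w$, having fixed a direction and a bigrading for each word. The automorphism $\mu$ replaces $\lambda$ by $-\lambda$ on odd bands and fixes the others.

\begin{Thm*}[{\cite[Theorem 1.5 and Section 5]{KWZ19}}]
Let $U$ be a bounded complex over $B$ on which $t$ is null-homotopic. Then $U\simeq\bigoplus_{w,g}g\cdot\gamma_w(V_{w,g})$, where $g$ runs over grading shifts. The modules $V_{w,g}$ are unique up to isomorphism. If $U'$ is another such complex, then $\Po\Hom(U,U')$ is the sum of
\[
(1+h)\sum_{w,g,g'}g'g^{-1}\dim\Hom(V_{w,g},V'_{w,g'})
\]
and a term which depends only on the dimensions of the modules.
\end{Thm*}

\begin{Lem}\label{lem:criterion}
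Let $U$ be as above. If $\Po\Hom(U,U)=\Po\Hom(\mu U,U)$, then $\mu U\simeq U$.
\end{Lem}
\begin{proof}
Subtract the two sides, divide by $1+h$, and take the constant term. This gives $\sum\dim\End(V_{w,g})=\sum\dim\Hom(\mu V_{w,g},V_{w,g})$. The form $\dim\Hom$ is symmetric and positive definite on the split Grothendieck group of finite-dimensional $\bq[\lambda^{\pm1}]$-modules, and $\mu$ is an isometry. So $\mu V_{w,g}\cong V_{w,g}$ for all $w$ and $g$.
\end{proof}

\subsection{Dots and twists}\label{subsec:twists}

Let $p$ and $p'$ lie on opposite sides of a crossing. The backwards saddle $\eta$ at that crossing satisfies
\[
[d,\eta]=X_p+X_{p'},\qquad (X_p-X_{p'})\eta=0,\qquad \eta^2=0 .
\]
It commutes with all dots, and the maps $\eta$ at different crossings anticommute. The dg algebra on $X_p,X_{p'},\eta$ with these relations is quasi-isomorphic to $A$ through either dot. So moving a marked point past a crossing changes the complex of modules only by a quasi-isomorphism and the sign of its dot. See \cite{HN,BS,LS}.

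Write $\otimes$ for horizontal composition of tangles. For $n>0$, the bracket of $n$ horizontal full twists is
\[
\tau_n=\bigl[I\xrightarrow{S}E\xrightarrow{x}E\xrightarrow{y}E\xrightarrow{x}\cdots\xrightarrow{x}E\bigr],
\]
with $2n$ copies of $E$, the last in degree zero. Let $\tau_{-n}$ be the reversed complex, which begins in degree zero, and let $\tau_0=I$. Then $\tau_a\otimes\tau_b\simeq\tau_{a+b}$. For $n\neq0$, call the $E$ in degree zero the \emph{head} of $\tau_n$ and the $I$ its \emph{tail}. From the complex $\Hom(I,\tau_{b-a})$ one reads off two facts.
\begin{itemize}
\item If $a\ne b$, then $\Hom^0(\tau_a,\tau_b)$ is free of rank one over $\bq[y]$.
\item $\Hom^{-1}(\tau_a,\tau_b)$ has dimension one if $b\geq a+2$, and vanishes otherwise.
\end{itemize}
For $n>0$ the generator $\epsilon\co\tau_n\to I$ is the saddle on the head. It becomes an equivalence after composition with $E$. So a tensor product of generators $\tau_a\to\tau_b$ with $a>b$ is again a generator.

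The limit of the $\tau_n$ is
\begin{equation}\label{eq:tauinf}
\tau_\infty=E\otimes_{\End(E)}\End(E)[\xi,u],\qquad d\xi=x,\quad du=y\xi ,
\end{equation}
where $\xi$ is odd and $u$ is even. The second factor is a free resolution of $\End(E)/x=A$. Thus an infinite twist cuts two strands and identifies, in the derived sense, the dots on the two sides of the cut.

Finally, let $c$ be a \emph{chord} of a crossingless diagram, that is, an arc which meets it only at its endpoints. Push a finger from the first endpoint along $c$, almost to the second. A small disk around the gap meets the diagram in a copy of $I$. We call this disk the \emph{slot} of $c$. Putting $E$ in the slot is surgery along $c$.

\subsection{The belt}

Let $\Theta$ be $\tau_1$ stacked above $\tau_{-1}$. This is $I$ together with an encircling unknot $C$, the \emph{belt}, which passes over both strands on one side and under both on the other. Let $X_C$ be the dot on the left of the two edges which join the twists.

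Each twist supplies a null-homotopy of $x$ made from its two maps $\eta$. Their difference is a chain map $\zeta\co\Theta\to\Theta$ of degree $-1$. It is the total homotopy for sliding a dot once around $C$.

\begin{Lem}\label{lem:belt}
There is an equivalence $\Theta\simeq\tau_1\oplus\tau_{-1}$ under which
\[
2X_C\simeq\begin{pmatrix}-z&g\\ f&z\end{pmatrix}.
\]
Here $f\co\tau_1\to\tau_{-1}$ and $g\co\tau_{-1}\to\tau_1$ are both given by $y$ between the heads. The map $f$ is a generator, and $g$ is $y$ times a chain map. The class of $\zeta$ is a nonzero element of $\Hom^{-1}(\tau_{-1},\tau_1)$.
\end{Lem}
\begin{proof}
Let $u_0,u_1,u_2$ and $v_0,v_1,v_2$ be the generators of $\tau_1$ and $\tau_{-1}$, in order. Write $[ij]$ for $u_i$ stacked above $v_j$, and use the sign $(-1)^i$ on the lower factor. The term $[02]$ is $I$ with a circle. Cancel its summand labeled $X$ against $[01]$ and its summand labeled $1$ against $[12]$. Put $e=[20]-[11]$ and $e'=[20]+[11]$. What remains is
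\[
\bigl([00]\xrightarrow{S}[10]\xrightarrow{x}e\bigr)\ \oplus\ \bigl(e'\xrightarrow{2x}[21]\xrightarrow{S}[22]\bigr).
\]
The inclusion adds to $[11]$ a saddle to the summand $1$ of $[02]$. The projection sends the summand $X$ to $[11]$ by $-S$. So $2X_C$ acts by $y-z$ on $[00]$, by $y+z$ on $[22]$, by $x-y$ on $[11]$, and by $x+y$ on $[10]$, $[20]$, and $[21]$.

Subtract $x$, which is null-homotopic. Also subtract $y$ on $[00]$, $[10]$, $[21]$, and $[22]$, which is null-homotopic by the reversed saddles. This leaves the stated matrix. The identity $e'\to e$ is a chain map and the identity $e\to e'$ is not, which proves the claims about $f$ and $g$.

Up to homotopy, the null-homotopies of $x$ are $u_2\mapsto u_1$ and $v_1\mapsto v_0$. So $\zeta(e')=2[10]$ and $\zeta([21])=-e$. A map of minimal complexes with an invertible component is not null-homotopic.
\end{proof}

\begin{Def}\label{def:beta}
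Let $\beta=\cone(X_C\co\Theta\to\Theta)$. Let $\vartheta\co\beta\to\beta$ be the map of bidegree zero which sends the first copy of $\Theta$ to the second by $\zeta$.
\end{Def}

\section{Wires}\label{sec:wires}

\begin{Def}
A \emph{block} with a finite set of \emph{ports} is a bounded complex of finite-dimensional graded modules over the polynomial ring with one variable $X_a$ for each port $a$. We consider blocks up to quasi-isomorphism. A \emph{virtual block} is an integer combination of blocks, with direct sum as addition. To attach a \emph{wire} is to take the cone of $X_a-X_b$ or of $X_a$.
\end{Def}

We may also forget ports and tensor blocks over $\bq$. If $L$ is a link diagram with marked points, then $\CKh(L)$ is a block.

\begin{Def}
A virtual block $\Delta$ is \emph{null} if, for every marked link $L$ and every set of wires on $\Delta\otimes\CKh(L)$, the result has Poincar\'e polynomial zero.
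\end{Def}

For a marked tangle $T$ and a bounded complex $Y$ over $B$, define a block
\[
M_Y(T)=\Hom(Y,\BN{T})/t .
\]

\begin{Prop}\label{prop:null}
Suppose that Theorem \ref{thm:main} is false. Then $M_Y(T)-M_{\mu Y}(T)$ is null for every $Y$ and every marked horizontal tangle $T$.
\end{Prop}

To prove this we have to build a wire out of links. We use the following result of Rozansky \cite{Roz}; see also \cite{Willis}, and \cite{MMSW} for the version over $\bq[t]$. Note that $B$ is the arc algebra on four points, so a tangle $\Phi$ from four points to four points gives a complex of $B$-bimodules.

\begin{Thm*}[\cite{Roz,Willis,MMSW}]
After shifts, the brackets of $m$ full twists on four strands converge, as $m\to\infty$, to a projective resolution of $B$ over $B\otimes_{\bq[t]}B^{\mathrm{op}}$. Hence the closures of their compositions with $\Phi$ converge to the Hochschild complex $\HH(B;\Phi)$ over $\bq[t]$, compatibly with the dots on $\Phi$.
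\end{Thm*}

Convergence means eventual agreement in each range of degrees $[-n,\infty)$.

Let $R=\bq[X,X']/(X^2-X'^2)$. A \emph{kernel} is a bounded-above complex of $R$-modules with finitely generated homology in each degree. A link with two marked points \emph{on different components} gives a kernel, its bracket. Let $\cL$ be the closure of these under shifts, integer combinations, and limits. It is closed under exchanging $X$ and $X'$. By connected sum, it is also closed under the composition $K\circ K'=K\otimes^{\mathbf L}_AK'$.

The bracket of a trefoil is the sum of shifts of $A$ and $\Kos(X)$. Using split links, we see that $\cL$ contains the Koszul complex $\Sq=\Kos(X,X')$ over $R$. Define also
\[
\Wr_\lambda=\Kos(X'-\lambda X,\ X^2),\qquad \Fl_\lambda=R/(X'-\lambda X).
\]
If $\lambda^2\ne1$, then $\Fl_\lambda\cong\bq[X]/(X^2)$, and $\Wr_\lambda$ is the sum of two shifts of $\Fl_\lambda$.

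\begin{Lem}\label{lem:flux}
$\cL$ contains a complex of $\Fl_3$-modules of the form $\Fl_3\oplus K_1$, where $K_1$ lies in negative degrees.
\end{Lem}
\begin{proof}
Let $K=\HH(B;\Phi)$, where $\Phi$ is the braid $\sigma_1\sigma_2$ on four strands. Take $X=X_1$ and $X'=X_4$. Then $K\in\cL$.

The signed dots $(-1)^iX_i$ sum to zero in $B$. The first three are homotopic on $K$: use the maps $\eta$ to pass through $\Phi$, and the shuffles with the central elements $X_i$ to pass through the bar resolution. These homotopies anticommute, square to zero, and commute with dots. So $K$ is a dg module over the Koszul algebra on $X'-3X$, which is quasi-isomorphic to $\Fl_3$.

It remains to see that the top homology of $K$ is $\Fl_3$, for then it splits off. In Temperley--Lieb notation, $\Phi=[1\to e_1\oplus e_2\to e_1e_2]$. Each of $e_1$, $e_2$, and $e_1e_2$ is a tensor product over $A=\bq[X_4]$ of a projective left and a projective right $B$-module. By the trace property, their Hochschild complexes are $\HH(A)$ tensored over $A$ with $\End(I)$, $\End(E)$, and $\Hom(I,E)$. The map $\End(I)\oplus\End(E)\to\Hom(I,E)$ is onto and has kernel $Z$. So the top homology of $K$ is the cokernel of $\HH_0(B)\to Z$.

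The $Z$-module $\HH_0(B)$ is generated by the two idempotents. On the idempotent of $I$, the saddle $1\to e_1$ splits a circle and gives $2X_1=y+z$ in $\End(I)$, while the saddle $1\to e_2$ gives $S^2=y$ in $\End(E)$. So this idempotent maps to $y+z\in Z$. Likewise the other maps to $y-x$. The cokernel is $\bq[y]/(y^2)$, on which $2X_1=y$ and $2X_4=3y$.
\end{proof}

\begin{Lem}\label{lem:wire}
$\Wr_1\in\cL$.
\end{Lem}
\begin{proof}
Let $\lambda^2,\nu^2\notin\{0,1\}$, and let $K$ be a complex of $\Fl_\nu$-modules. We claim that $\Fl_\lambda\circ K$ is a sum of shifts of $\Sq$ and $\Wr_{\lambda\nu}$.

Replace $K$ by a complex of free $R$-modules. Then $\Fl_\lambda\circ K=K/X^2K$, with new left dot $\tilde X=X/\lambda$. On $K$ we have $\tilde X^2-X'^2=(\lambda^{-2}-1)X^2$. Therefore
\[
\Fl_\lambda\circ K\simeq K\otimes^{\mathbf L}_{\bq[\tilde X,X']}R .
\]
Over this polynomial ring, $K$ comes from the principal ideal domain $\bq[\tilde X,X']/(X'-\lambda\nu\tilde X)$. So it is the sum of its homology modules, which are sums of $\bq$ and $\bq[\tilde X]/(\tilde X^2)$. This proves the claim. Taking the cone of the left dot shows that $\Sq\circ K$ is a sum of shifts of $\Sq$. The same statements hold for compositions in the other order.

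Write $K_n$ for the $n$th power of $K_1$ under $\circ$. It lies in degrees at most $-n$. By adding Koszul homotopies, it is equivalent to a complex of $\Fl_{3^n}$-modules. By induction,
\[
(\Fl_3\oplus K_1)^{\circ n}\simeq a_n\Fl_{3^n}\oplus b_n\Sq\oplus K_n ,
\]
where $a_n$ and $b_n$ are power series in $h^{-1}$ over $\bz[q^{\pm1}]$ and $a_n$ has constant term $1$. Compose this kernel with the one obtained by exchanging $X$ and $X'$. We find that $\cL$ contains the sum of $a\Wr_1\oplus b\,\Sq$ and a kernel in degrees at most $-2n$, where $a$ again has constant term $1$. Subtract $b\,\Sq$, divide by $a$, and let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:null}]
Let $U=\BN{T}\otimes\Kos(t)$. Up to the same shifts, $\Hom(U,U)$ and $\Hom(\mu U,U)$ compute two copies of $\Kh(\overline T\cup T)$ and of $\Kh(\overline T\cup\mu T)$. So $\mu U\simeq U$ by Lemma \ref{lem:criterion}, and hence
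\begin{equation}\label{eq:basic}
\Po M_Y(T)=\Po M_{\mu Y}(T)
\end{equation}
for every horizontal $T$. Since $M_Y(T\sqcup L)=M_Y(T)\otimes\CKh(L)$, it remains to show that \eqref{eq:basic} survives the attachment of wires.

Let $p$ and $p'$ be marked points of $T$, and let $K$ be the kernel of a link. Place the link beside $T$, and join its marked points to $p$ and $p'$ by two ribbons with $m$ full twists. Each ribbon merges a new closed component into an old component, so the resulting tangle is horizontal. Let $m\to\infty$. By \eqref{eq:tauinf} the ribbons are cut, and the halves may be retracted by moving marked points past crossings. (Insert a kink if a sign needs to be corrected.) The limit is $M_Y(T)\otimes_R^{\mathbf L}K$, where $R$ acts by $X_p$ and $X_{p'}$.

We can do this at any number of pairs of marked points at once. The resulting identity is additive and continuous in each kernel, so it holds for all kernels in $\cL$. Because $X_p^2=0$ on $M_Y(T)$, the kernel $\Wr_1$ gives two copies of the cone of $X_p-X_{p'}$. Connected sum with a trefoil gives the cone of $X_p$ in the same way.
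\end{proof}

\section{Admissible blocks}\label{sec:admissible}

\begin{Def}
A virtual block $W$ is \emph{admissible} if $\Delta\otimes W$ is null whenever $\Delta$ is null.
\end{Def}

Link complexes are admissible. Admissibility is preserved by shifts, integer combinations, tensor products, wires, and forgetting ports. A nonzero polynomial factor in $h$ and $q$ may be canceled. Taking mirror images shows that the dual of a null block is null, so the dual of an admissible block is admissible. The unknot gives the admissible block $\bar A=\bq[X]/(X^2)$. With a wire it gives $\bq$, on which the dot acts as zero.

\begin{Lem}\label{lem:N}
Let $N=\bq[X_a,X_b]/(X_a,X_b)^2$, with a third port $c$ acting by $X_c=X_a+X_b$. Then $N$ is admissible.
\end{Lem}
\begin{proof}
Let $\bar B=B/X_4B$. The blocks of the torus links $T(4,4m)$, with the wire $X_4$, converge to two copies of $\HH(B;\bar B)$. We show that, as a complex of modules over $X_1,X_2,X_3$, this is a sum of shifts of the dual $N^\vee$ and of $\bq$, with $N^\vee$ present. It follows that $N^\vee$, and hence $N$, is admissible.

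We may take the Hochschild complex over $\bq$ instead of $\bq[t]$. Indeed, the relative complex is obtained from the absolute one by derived base change along $\bq[t,dt]\to\bq[t]$, where $\bq[t,dt]$ is the Hochschild algebra of $\bq[t]$, acting by shuffles. This action factors through the Hochschild algebra of $\bq[X_4]$ with coefficients in $\bq$, which is $\bq[dX_4]$. There $t$ and $dt=2X_4\,dX_4$ vanish. So the relative complex is a sum of shifts of the absolute one.

Write $D$ for either of the loops $z$ and $-x$, so that $D=S^2$ in $\bar B$. The algebra $B$ is quadratic and monomial, so the absolute complex is computed by its Koszul resolution (compare \cite{Bardzell}). The term of length $n$ is spanned by pairs $(w;v)$, where $w=w_1\cdots w_n$ is a path alternating between $D$ and $S$, and $v\in\bar B$ closes it up. The differential is
\[
d(w;v)=(w_2\cdots w_n;\,vw_1)+(-1)^n(w_1\cdots w_{n-1};\,w_nv).
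\]
A closed path $w$ contributes $e_w=(w;1)$ and $c_w=(w;S^2)$. Any other path contributes $s_w=(w;S)$. A dot sends $e_w$ to a multiple of $c_w$ which depends only on the base vertex, and kills $c_w$ and $s_w$.

The terms of length zero and the two terms $s_S$ form a direct summand, which is quasi-isomorphic to the sum of $N^\vee$ and a shift of $\bq$. In the complement, let $w$ run over the paths $D\cdots D$ of length $1$ modulo $4$. The elements $s_{Sw}$ and $c_w=ds_{Sw}$, together with $e_w$ and $de_w$ when $w$ has length at least five, span an acyclic complex of submodules. Pass to the quotient and consider its cycles.
\begin{itemize}
\item In lengths $1$ and $2$ modulo $4$, the dots act as zero.
\item In length $3$ modulo $4$, the elements $de_w$ are independent and the other generators are cycles. So no cycle involves an $e_w$.
\item In length $0$ modulo $4$, a cycle has opposite coefficients on $e_{Dw}$ and $e_{wD}$, as one sees from the coefficient of $c_w$ in its boundary. A dot sends $e_{Dw}-e_{wD}$ to a multiple of $de_{DwD}$, which is zero in the quotient.
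\end{itemize}
So the dots kill every cycle, and the quotient is a sum of shifts of $\bq$.
\end{proof}

\subsection{Cube complexes}

A \emph{cube complex} is a bounded complex of finite-dimensional representations of the poset $\{0<1\}^r$. We regard it as a block with $r$ ports: the vertex $d$ has weight $\sum d_i$, and the dots are the edge maps. A virtual block is \emph{cubical} if it is presented as a finite sum $\sum_jq^jW_j$ of virtual cube complexes. Its \emph{faces} are obtained by setting some coordinates equal to zero.

The \emph{contraction} of two ports $a,b$ of a cube complex $W$ is
\[
\langle W\rangle=\cone(W_{00}\to W_{10}\oplus W_{01}).
\]
If we attach the wire $X_a-X_b$ and forget $a$ and $b$, then the result splits by weight as
\begin{equation}\label{eq:contract}
W_{00}+q\langle W\rangle+q^2W'+q^3W''
\end{equation}
for some cube complexes $W'$ and $W''$. So subtracting a face from a wire gives the contraction, up to terms of higher weight.

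\begin{Prop}\label{prop:cubes}
Every cube complex is admissible.
\end{Prop}
\begin{proof}
Call a cube complex $W$ \emph{leading} if some cubical block $W+\sum_{j>0}q^jW_j$ is admissible together with all of its faces. It suffices to show that every cube complex is leading. For then, by repeated substitution, $W$ differs from an admissible block by terms of arbitrarily high weight. Leading complexes are closed under tensor products and, by \eqref{eq:contract}, under contraction. The square $N$, with the port $c$ forgotten, is leading. So is $\bar A$.

We need one more example. Take a round unknot with three disjoint chords, where $c_2$ is interlaced with $c_1$ and $c_3$ and lies on the other side of the circle. Put $\tau_1\otimes\Theta$ in each slot, and take the three belts as ports. For each copy of $\Theta$, attach the wires $X_1$ and $X_4$ at its two left ends. This makes the entries $z$ and $g$ of Lemma \ref{lem:belt} null-homotopic. The action of a polynomial ring in one variable is determined up to quasi-isomorphism by the homotopy class of that variable. So we may replace each slot by the edge $\epsilon\co\tau_2\to I$, and the block is cubical. Its faces come from links in the same way, so they are admissible too.

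Normalize weights so that $\epsilon$ and the unit of the unknot have weight zero. A generator with $j$ slots resolved as $E$ and with $n$ circles has weight at least $(j+1-n)/2\geq0$. Its weight is zero exactly when every $\tau_2$ contributes its head, the corresponding chords are not interlaced, every circle is labeled $1$, and no Koszul generator appears. The edges between such generators are merges, so they are isomorphisms. Hence the following representation $\Pi$ is leading: it is $\bq$ at the vertices with $d_2=1$ or $d_1=d_3=1$, with identity maps, and zero elsewhere.

Contracting a port $V_0\to V_1$ with $(0\to\bq)$, $(\bq=\bq)$, and $(\bq\to0)$ gives $V_0$, $V_1$, and $\cone(V_0\to V_1)$, respectively. Therefore leading complexes are closed under these operations:
\begin{enumerate}
\item setting a coordinate equal to $1$ (contract with $\bar A$);
\item setting two coordinates equal to each other (contract with ports $1$ and $3$ of $\Pi$);
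\item replacing a coordinate by the minimum of two new ones (contract with port $2$ of $\Pi$);
\item replacing $V_0\to V_1$ by $V_1\to\cone(V_0\to V_1)$ (contract with $N$).
\end{enumerate}

Let $\Sigma$ be a finite flag complex. Applying (2) to $\Pi$ gives the representation supported where $d_v=1$ or $d_w=1$. Take one copy for each non-edge $vw$ of $\Sigma$, and one copy of $\bar A$ for each vertex. By (2) we obtain the representation which is $\bq$ exactly when $\{v:d_v=0\}$ is a simplex, possibly empty. Applying (4) at every port gives the reduced chain complexes of the subcomplexes induced on $\{v:d_v=1\}$.

Now label each vertex of $\Sigma$ by an element of $\{0,1\}^r$. Let $\Sigma(s)$ be induced on the vertices with label at most $s$. By (1), (2), and (3), the cube complex $s\mapsto\widetilde C_*(\Sigma(s))$ is leading.

Up to shift, every cube complex $W$ has this form. Replace $W$ by a bounded complex of projectives, with each generator labeled by the vertex at which it is born. Starting from a point with label $0$, attach one cell for each generator, in dimensions between $n$ and $2n-2$ for some large $n$. The boundary of a generator with label $s$ is a cycle in the earlier cells with label at most $s$. By the rational Hurewicz theorem, a nonzero multiple of it is spherical there. Rescale the generator and attach its cell along this sphere. Using simplicial mapping cones, we obtain a labeled simplicial complex whose diagram of reduced chains is $W$. Let $\Sigma$ be its barycentric subdivision.
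\end{proof}

\subsection{Recovering the basepoint action}

Let $\Gamma$ be the block $\bar A\oplus\bar A$ with two ports. The first acts by $X$ on both summands. The second maps the first summand to the second by $X$.

\begin{Lem}\label{lem:gamma}
$\Gamma$ is admissible.
\end{Lem}
\begin{proof}
Let $W=\bq[X_b]/(X_b^2)\oplus\bq[X_a]/(X_a^2)$, where each of $X_a,X_b$ kills the other summand. Let a third port $e$ send the element $1$ of the first summand to the element $X_a$ of the second. This is a cube complex, supported at $(a,b,e)=100$, $110$, $001$, and $101$.

Wire $a$ and $b$ to $N$, and keep only the ports $c$ and $e$. The result is $W\otimes^{\mathbf L}_{\bq[X_a,X_b]}N$, and it is admissible. The minimal resolution of $N$ has ranks $1,3,2$, and its quadratic differential vanishes on $W$. So we get the direct sum of $\Gamma$ and the cone of
\[
\begin{pmatrix}X_b&0\\-X_a&X_b\\0&-X_a\end{pmatrix}\co W^2\to W^3 .
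\]
It suffices to show that this cone is a sum of shifted cube complexes. View the port $e$ as a weight-preserving arrow in the derived category of $\bq[X_c]$. With the weights of generators in parentheses, the arrow has the form
\[
\bar A(2)\oplus\bq(2)^2\oplus\bq(4)^2[1]\longrightarrow\bar A(1)\oplus\bq(1)^2\oplus\bq(3)^2[1].
\]
The summands $\bar A(2)$ and $\bar A(1)$ come from the third and first rows of the matrix, so the component between them is zero. By weights, the only other possible components are those of $\bq(2)^2\to\bar A(1)\oplus\bq(3)^2[1]$. Every map $\bq(2)\to\bq(3)[1]$ extends over the inclusion $\bq(2)\to\bar A(1)$. So the arrow splits into copies of these two maps and zero maps on single summands. Each of these is a shifted cube complex.
\end{proof}

\begin{Thm}\label{thm:modules}
Let $M$ and $M'$ be blocks with ports $1,\dots,n$, on which the dots square to zero. Suppose that $M-M'$ is null. Then for every $r$ there are bigraded isomorphisms
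\[
\phi_d\co H(M)\to H(M'),\qquad d\in\{0,\dots,r\}^n,
\]
such that $\phi_{d'}X_i=X_i\phi_d$ whenever $d'$ is obtained by adding one to $d_i$.
\end{Thm}
\begin{proof}
Wiring the first port of $\Gamma$ to the port $i$ of $M$ gives two copies of the edge $X_i\co M\to M$, because $X_i^2=0$. Do this $r$ times at each port, and keep only the new edge directions as ports. After canceling the polynomial factor, we get a cubical block $\mathbf M=\bigoplus q^j\mathbf M_j$ with a copy of $M$ at every vertex of $\{0,1\}^{nr}$. The difference $\mathbf M-\mathbf M'$ is null, and so are its faces. We claim that $\mathbf M_j\simeq\mathbf M'_j$ for all $j$. The theorem follows by taking homology and restricting to a maximal chain in each factor $\{0,1\}^r$.

Suppose the claim holds below $j$, so that those terms cancel. Tensor with a cube complex $W$ on $nr$ ports, and contract all ports in pairs using \eqref{eq:contract}. By Proposition \ref{prop:cubes} the result is null. Its lowest term shows that the contractions of $\mathbf M_j$ and $\mathbf M'_j$ with $W$ have the same Poincar\'e polynomial.

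Contraction with a projective $W$ is evaluation at a vertex, so this pairing is the derived tensor product over the incidence algebra of the cube. That algebra has finite global dimension. Hence $\dim\Hom(V,\mathbf M_j)=\dim\Hom(V,\mathbf M'_j)$ for all $V$ in its bounded derived category.

An indecomposable $V$ begins an Auslander--Reiten triangle $V\to V'\to V''\to V[1]$, by \cite{Happel}. The alternating sum of $\dim\Hom(-,\mathbf M_j)$ over $V,V',V''$ is a fixed positive multiple of the total multiplicity of $V$ and $V[1]$ in $\mathbf M_j$. Since the complexes are bounded, these totals determine all multiplicities.
\end{proof}

\section{Moving a summand around the belt}\label{sec:loop}

Identify an annular neighborhood of $C$ in the diagram of $\Theta$ with $(\br/12\bz)\times[-1,1]$. The two open strands cross it together in two places, which we call \emph{gates}. Put the gates over the intervals $(1,2)$ and $(7,8)$.

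For $i\in\bz/6\bz$, let $c_i$ be a chord of $C$ from $2i$ to $2i+3$, on one side of $C$ for odd $i$ and on the other for even $i$. Consecutive chords are interlaced. Only $c_0$ passes the first gate, and only $c_3$ passes the second. Form the six slots, letting the fingers cross each gate in the same way as $C$.

For $s\subset\bz/6\bz$, let $\Theta_s$ be the complex with $\tau_\infty$ in the slots belonging to $s$ and $I$ in the others. The maps $\epsilon$ give a loop of twelve arrows
\begin{equation}\label{eq:loop}
\Theta_{12}\leftarrow\Theta_{123}\to\Theta_{23}\leftarrow\Theta_{234}\to\cdots\leftarrow\Theta_{012}\to\Theta_{12}.
\end{equation}

\begin{Prop}\label{prop:loop}
The maps in \eqref{eq:loop} are homotopy equivalences. There is a decomposition
\[
\Theta_{12}\simeq\Theta\oplus(V_+\otimes\beta)\oplus(V_-\otimes\beta)
\]
in which the composite around the loop is a nonzero scalar multiple of
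\[
1\oplus(1+\vartheta)\oplus-(1+\vartheta),
\]
for one choice of the sign of $\zeta$. The $V_\pm$ are nonzero bigraded vector spaces, bounded above and finite-dimensional in each degree.
\end{Prop}

We use a standard rigidity argument to pass through the gates.

\begin{Lem}\label{lem:rigid}
Let $\Phi$ and $\Phi'$ be linear functors from a weight-graded $\bq$-linear category to bounded complexes of tangles. Suppose that $\Hom^i(\Phi a,\Phi'b)=0$ for all $a,b$ and all $i<0$. Then a natural transformation $\Phi\to\Phi'$ in the homotopy category lifts to an $A_\infty$ natural transformation, uniquely up to homotopy. In particular, it extends to bounded-above complexes, naturally in chain maps and compatibly with composition.
\end{Lem}
\begin{proof}
Filter the complex of $A_\infty$ transformations by length. On the first page, the terms of length $p$ have total degree at least $p$. So the homology in degree zero is the space of natural transformations in the homotopy category.
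\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:loop}]
First ignore the gates. Draw the chords $c_i$, $i\in\bz$, on a line, and let $J_s$ be the complex of the resulting two-ended tangle. It is a complex of free $A$-modules. By \eqref{eq:tauinf} it is also a commutative dg algebra, with one factor $A$ for each component after surgery and with generators $\xi_i,u_i$ for $i\in s$. (It is the Hochschild complex of $A$ over a graph; compare \cite{TW}.) Choose signs so that $d\xi_i$ is the dot on the outer side of $c_i$ minus the dot on the inner side.

Surgery on $c_1$ and $c_2$ leaves a single arc, so
\[
J_{12}=A[\xi_1,\xi_2,u_1,u_2],\qquad d\xi_i=0,\quad du_i=2X\xi_i .
\]
Surgery on $c_1,c_2,c_3$ leaves an arc and a circle. The arc contains the outer sides of $c_1$ and $c_3$. The circle contains their inner sides and both sides of $c_2$. Each of the maps $J_{12}\leftarrow J_{123}\to J_{23}$ merges the circle into the arc and kills one pair $\xi_i,u_i$. So both are surjective quasi-isomorphisms of dg algebras. The elements $\xi_1-\xi_3$ and $\xi_2$ are cycles in $J_{123}$, so on homology the composite sends $\xi_1\mapsto-\xi_3$ and $\xi_2\mapsto\xi_2$.

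Repeat this six times and translate back. Since $J_{12}$ is semifree, the composite is represented by a dg algebra automorphism $\Psi$, and $\Psi(\xi_i)=-\xi_i$. By bidegrees, $\Psi(u_i)=-u_i+k_i\xi_1\xi_2$ for some scalars $k_i$. After replacing $u_i$ by $u_i-\frac12k_i\xi_1\xi_2$, the map $\Psi$ is $(-1)^n$ on monomials of length $n$. For $n>0$ these monomials span an exact de Rham complex, tensored with $A$, with its differential multiplied by $2X$. Hence
\[
J_{12}=A\oplus\bigl(V_+\otimes\Kos(X)\bigr)\oplus\bigl(V_-\otimes\Kos(X)\bigr),\qquad \Psi=1\oplus1\oplus-1 .
\]

Next let $G_n$ be the bracket of a gate crossing $n$ parallel strands, and write composition along the annulus as juxtaposition. Let $P\in\{I,E\}$ be viewed as a tangle from one strand to three. Reidemeister II moves give an equivalence $PG_3\simeq G_1P$. It commutes with dots up to homotopy, without signs because a gate has two strands. It commutes with the two saddles up to scalars, since the relevant morphism spaces are one-dimensional. These scalars are inverse to each other because $S^2$ is a sum of dots. So after rescaling, the equivalence is natural in $P$.

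Since $G_1$ is invertible, there are no morphisms of negative degree between these complexes, and Lemma \ref{lem:rigid} extends the equivalence to complexes $P$. In the same way $G_3P'\simeq P'G_1$ for $P'$ from three strands to one. With $J=PP'$, we get natural equivalences
\begin{equation}\label{eq:gate}
JG_1\simeq PG_3P'\simeq G_1J .
\end{equation}

There is another such equivalence. The dots before and after $G_1$ are homotopic, so Lemma \ref{lem:rigid} gives $\theta\co JG_1\simeq G_1J$, natural in the complex of free $A$-modules $J$. On $J=A$ it is the identity. On $J=\Kos(X)$ it is the identity plus the homotopy between the two dots, mapping the first copy of $G_1$ to the second.

For crossingless $P$ and $P'$, the two equivalences differ by a natural automorphism. This is an $\End(G_1)$-linear automorphism of the $B$-bimodule $B\otimes_A\End(G_1)$, where $\End(G_1)=A^{\otimes3}$. So it is multiplication by a central element of weight zero, which is a scalar. By the uniqueness in Lemma \ref{lem:rigid}, the composite \eqref{eq:gate} is a fixed scalar multiple of $\theta$ for all complexes.

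Now consider the half of \eqref{eq:loop} from $\Theta_{12}$ to $\Theta_{45}$. Slot $0$ contains $I$ throughout, so we retract its finger. Then \eqref{eq:gate} identifies this half with $\Theta\otimes_AJ_s$, where $J_s$ may be attached on either side of the second gate. At $s=\{1,2\}$ the tangle $P'$ is crossingless, and the first identification retracts the finger of $c_3$. At $s=\{4,5\}$ the tangle $P$ is crossingless, and the second identification straightens the same zigzag from its other end. This agrees with retracting the finger up to a weight zero automorphism of $G_1$, which is a scalar.

The other half of the loop is treated in the same way. So all twelve maps are equivalences. By naturality of $\theta$, their composite is a scalar multiple of $\Psi$ followed by the maps $\theta$ of the two gates. The homotopies of the two gates add up to $\pm\zeta$, so these two maps compose to $1+\vartheta$ on $\Theta\otimes_A\Kos(X)=\beta$.
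\end{proof}

\section{An odd band and mutation}\label{sec:odd}

On the complex $\beta\otimes\Theta\otimes\Theta$ we have the maps $y$, $z$, and $\vartheta$. Let $F$ be the product of the dots on the last two belts. Take ten copies $P_1,\dots,P_5,Q_1,\dots,Q_5$ of this complex, and let $\alpha\co\bigoplus P_i\to\bigoplus Q_i$ be the matrix
\begin{align*}
&P_1\xrightarrow{\ F\ }Q_1\xleftarrow{\ z\ }P_2\xrightarrow{\ \vartheta\ }Q_2\xleftarrow{\ yF\ }P_3\xrightarrow{\ z\ }Q_3,\\
&Q_3\xleftarrow{\ \vartheta\ }P_4\xrightarrow{\ z\ }Q_4\xleftarrow{\ \vartheta\ }P_5\xrightarrow{\ y\ }Q_5\xleftarrow{\ z\ }P_1 .
\end{align*}
Around this cycle, each of $y$, $z$, and $F$ occurs equally often in the two directions. So $\alpha$ is homogeneous in each of them separately.

Let $\cK$ be the tensor product, over $\bq[X_1,X_4]$, of $\Kos(X_1^2)$ and two copies of the minimal resolution of $\bq[X_1,X_4]/(X_1,X_4)^2$. It lies in degrees $[-5,0]$. Define
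\[
\Omega=\cone(\alpha)\otimes_{\bq[X_1,X_4]}\cK .
\]

\begin{Prop}\label{prop:odd}
$\mu\Omega\not\simeq\Omega$.
\end{Prop}
\begin{proof}
We find an odd band which occurs in $\Omega$ exactly once. Nonzero scalar coefficients play no role and are omitted.

\emph{Step 1: small models.} Write $2X_C=(f+g)+\operatorname{diag}(-z,z)$ as in Lemma \ref{lem:belt}. The two terms annihilate each other. Taken backwards in the cone $\beta$, they give null-homotopies of $y^2$ and $z^2$.

Expand $F$ on $\Theta\otimes\Theta\simeq\tau_2\oplus\tau_0\oplus\tau_0\oplus\tau_{-2}$. The terms with a single factor $z$ vanish, since $z$ kills $f$ and $g$. The terms $f\otimes g$ and $g\otimes f$ are endomorphisms of $I$ of weight two. So they, like $g\otimes g$ and $z\otimes z$, are combinations of multiples of $y^2$ and $z^2$. Thus $F\simeq1\otimes f\otimes f$. This maps $\beta_+=\beta\otimes\tau_2$ to $\beta_-=\beta\otimes\tau_{-2}$ and vanishes on the other summands.

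The complex $\beta_\pm$ is made of four twist complexes. Two of them are joined by $f$, and Gaussian elimination reduces that pair to
\[
\rho=\bigl[I\xrightarrow{S}E\xrightarrow{x}E\xrightarrow{y}E\xrightarrow{x}E\xrightarrow{S}I\bigr].
\]
The other two are joined by $g\co a\to b$. They are as follows.
\[
\begin{array}{c|ccc}
 & a & b & \text{degrees of }\rho\\ \hline
\beta_+ & \tau_1&\tau_3&[-7,-2]\\
\beta_- & \tau_{-3}&\tau_{-1}&[1,6]
\end{array}
\]
The head of $a$ has degree $-1$ and the head of $b$ has degree $0$. There are three arrows between the pieces: $y^2$ from the head of $a$ to the head of $b$, $z$ from the tail of $a$ to the last generator of $\rho$, and $z$ from the first generator of $\rho$ to the tail of $b$.

Index the generators $a_j$ and $b_j$ by their degrees in the unshifted twist complexes. Up to homotopy, the entries of $\alpha$ are these.
\begin{itemize}
\item $z$ acts on the four copies of $I$.
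\item $y$ acts on the two heads only. The homotopy reverses each arrow $S$ by $S$ and each arrow $y$ by the identity.
\item $F$ is $y$ from each head of $\beta_+$ to the corresponding head of $\beta_-$, and $yF$ is $y^2$. Indeed, before elimination $F$ is $y$ on all four heads, with no other terms for degree reasons. The two components on $\rho$ are the boundary of the map $y$ from the head of its $\tau_1$ in $\beta_+$ to the head of its $\tau_{-1}$ in $\beta_-$.
\item $\vartheta$ is $y\co a_0\to b_{-1}$ on $\beta_+$ and $y\co a_1\to b_0$ on $\beta_-$. These are chain maps, and move (iii) below shows that their cones are $\tau_{\pm2}\oplus\tau_{\pm2}$. So they span the one-dimensional space $\Hom^{-1}(a,b)$.
\end{itemize}

\emph{Step 2: changes of basis.} One direct summand of $\cone(\alpha)$ consists of the copies of $\beta_-$ in $Q_1,P_2,Q_2$ and the copies of $\beta_+$ in the other seven places. Write $aP_1$, $bP_1$, $\rho P_1$, and so on for its pieces. We simplify it by conjugating with maps $1+\kappa$, with $\kappa$ scaled to cancel an arrow. When one side of a square is canceled, the opposite side vanishes because $d^2=0$.

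(i) Let $P\to Q$ be labeled $y$, $F$, or $yF$, so that it is $y^k$ on heads. Let $\kappa$ be $y^{2-k}$ from the head of $aQ$ to the head of $bP$. This deletes the arrows $y^2$ inside $P$ and $Q$. Nothing else changes. Indeed, the only other arrow which could compose with $\kappa$ is an arrow $x$ into the head of $aQ$, and there is none when $k=2$.

(ii) Let $P\to Q$ be labeled $z$. There is a chain map $aQ\to\rho P$ taking the tail to the last generator, and a chain map $\rho Q\to bP$ taking the first generator to the tail. Each consists of identities and at most one saddle, and avoids the heads. Use these as $\kappa$. This deletes the four arrows $z$ inside $P$ and $Q$, and changes nothing else. The pieces $\rho P$ and $\rho Q$ split off together.

(iii) Let $P\to Q$ be labeled $\vartheta$, and write $a=aP$ and $b=bQ$. In the case of $\beta_+$, the head $a_0$ has one more outgoing arrow, $y^k\co a_0\to w$, and $w$ has no outgoing arrows. Conjugate first by
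\[
b_{-2}\mapsto a_0,\qquad b_{-3}\mapsto a_{-1},\qquad b_{-4}\mapsto Sa_{-2}.
\]
This replaces $b_{-2}\to b_{-1}$ by $b_{-2}\to w$. Then conjugate by $b_{-1}\mapsto y^{k-1}w$, which deletes $a_0\to w$.

In the case of $\beta_-$, the head $b_0$ has one more incoming arrow, $y^2\co w\to b_0$, where $w$ is the head of $bP_3$. Conjugate first by
\[
b_0\mapsto a_2,\qquad b_1\mapsto a_3,\qquad b_2\mapsto Sa_4 .
\]
This replaces $a_1\to a_2$ by $w\to a_2$. Then conjugate by $w\mapsto ya_1$, which deletes $w\to b_0$.

In both cases $a$ and $b$ are replaced by two copies of $\tau_{\pm2}$. One of them, $[a|b]$, is attached where the tail of $a$ and the head of $b$ were attached. The other, $[b|a]$, is attached where the tail of $b$ and the head of $a$ were.

\emph{Step 3: the band.} Now every generator meets exactly one power of $S$ and exactly one arrow $x$ or $z$. Following the arrows, we find a summand $\gamma$ which passes cyclically through
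\begin{gather*}
[aP_5|bQ_4],\quad aQ_4,\quad [aP_4|bQ_3],\quad aQ_3,\quad aP_3,\quad aQ_2,\quad \rho Q_2,\\
[bQ_2|aP_2],\quad bP_2,\quad bQ_1,\quad bP_1,\quad bQ_5,\quad bP_5,\quad \rho P_5 .
\end{gather*}
The number of arrows $x$ in $\gamma$ is
\[
2+1+2+1+1+3+2+2+1+1+3+3+3+2=27 .
\]
The $P_i$ are shifted down by one in the cone. So $\gamma$ reaches degree $-8$, in $\rho P_5$. It has exactly one generator in the top degree $6$, in $\rho Q_2$. In particular its word is not a proper power, and $\gamma$ is an odd band.

Every other generator of degree $6$ in $\cone(\alpha)$ lies either in $\rho P_2\cup\rho Q_1$ or in a summand built only from copies of $\beta_-$. Hence
\[
\cone(\alpha)\simeq\gamma\oplus\Omega'\oplus\Omega'',
\]
where $\Omega'$ lies in degrees at most $5$ and $\Omega''$ lies in degrees at least $-2$.

\emph{Step 4: tensoring with $\cK$.} Neither $\Omega'\otimes\cK$ nor $\Omega''\otimes\cK$ meets both of the degrees $-8$ and $6$. The complex $\gamma\otimes\cK$ has a single generator in degree $6$. So the word of $\gamma$, with its bigrading, occurs at most once in $\Omega$. We check that it does occur.

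Put $v=X_1+X_4=x+y$. The ideal $(X_1,X_4)^2$ is generated by $v^2,vz,z^2$, and $vz=0$ in $B$. On $\gamma$, reversing each arrow $z$ by $z$ gives a null-homotopy of $z^2$ which is killed by $v$. In the same way, $x^2$ has a null-homotopy which is killed by $z$.

So does $y^2$. Reverse each arrow $S^k$ by $S^{4-k}$. When $k=4$ the reversed arrow is an identity of heads, and we extend it to a chain map of twist complexes. The cases which occur in $\gamma$ are $\tau_2\to\tau_1$, $\tau_{-1}\to\tau_{-2}$, and $\tau_{-3}\to\tau_1$. In each, the extension consists of identities of $E$ and at most one saddle.

The null-homotopies of $v^2$ and $z^2$, together with zero for $vz$, satisfy the two syzygies of the ideal. So they define a retraction onto $\gamma$ from its tensor product with the minimal resolution. They also show that $t$ is null-homotopic. Applying this to the three factors of $\cK$, we see that $\gamma$ is a summand of $\gamma\otimes\cK$.

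Thus $\Omega$ contains the word of $\gamma$ with a local system $\lambda$ of rank one, and $\mu\Omega$ contains it with the local system $-\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that the theorem is false. Take the diagram of Section \ref{sec:loop}, put $\tau_m\otimes\Theta^{\otimes m}$ in each of its six slots, and compose on the right with $\Theta\otimes\Theta$. Call this horizontal tangle $T_m$. Mark the ends $1$ and $4$, the component $C$, and the other $6m+2$ belts.

Let $Y$ be $\Omega$ or $\mu\Omega$. Wire two copies of $N$ to the ports $1$ and $4$ of $M_Y(T_m)$, so that their third ports act as $X_1+X_4$ and $X_1-X_4$. The homology of the resulting block is
\[
H_Y=H\bigl(\Hom(Y,\BN{T_m}\otimes\cK)\bigr).
\]
Since $x$ is null-homotopic, the two new ports act on it as $y$ and $z$. By Proposition \ref{prop:null} and Lemma \ref{lem:N}, the difference of the two blocks is null. So Theorem \ref{thm:modules} gives isomorphisms $\phi_d\co H_\Omega\to H_{\mu\Omega}$ for $d$ in a box as large as we like.

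Let $K_Y\subset H_Y$ be the kernel of $X_C$. Let $e_i$ be the product of the dots on the $m$ belts in slot $i$. Define a linear relation $\sim$ on $K_Y$ by declaring $u_1\sim u_7$ if there are $u_2,\dots,u_6$ and $v_1,\dots,v_6$ in $K_Y$ with
\[
u_i=e_{i+2}v_i,\qquad u_{i+1}=e_iv_i\qquad(1\le i\le6).
\]
Let $K_Y^{\mathrm{reg}}$ be its regular part. This is the space of vectors which lie on a bi-infinite $\sim$-chain, modulo the span of those on such a chain which is eventually zero in some direction. The relation induces an automorphism $\omega$ of $K_Y^{\mathrm{reg}}$, and $y$, $z$, and $F$ act there too. Each $e_i$ is used once in each direction. So for $d$ away from the boundary of the box, $\phi_d$ preserves the relation and commutes with $\omega$.

We now compute $\omega$. Split each belt in each slot by Lemma \ref{lem:belt}. This decomposes $H_Y$ and $K_Y$ into summands, one for each choice of $\tau_1$ or $\tau_{-1}$ at each belt. The strands in the slots belong to $C$, so their dots vanish on $K_Y$. Therefore each belt dot acts on $K_Y$ through $f$ alone. Hence $e_i$ is a nonzero multiple of $\epsilon\co\tau_{2m}\to I$ on the summands with $\tau_1$ at every belt of slot $i$, and is zero on the others.

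A sequence of summands connected by these maps for a full period must switch every slot on and off. It is therefore the sequence \eqref{eq:loop}, with $\tau_{2m}$ in place of $\tau_\infty$. All other sequences are finite and contribute nothing to the regular part.

Normalize weights as in \eqref{eq:loop}. In any fixed range of degrees, we may replace $\tau_{2m}$ by $\tau_\infty$ once $m$ is large. By Proposition \ref{prop:loop}, $\omega$ then has eigenvalues $\pm c$, for a nonzero scalar $c$ which does not depend on $Y$. Since $X_C$ is null-homotopic on $\beta$, the generalized eigenspace for $-c$ is all of
\[
V_-\otimes H\bigl(\Hom(Y,\beta\otimes\Theta\otimes\Theta\otimes\cK)\bigr),
\]
and there $\vartheta=-c^{-1}\omega-1$.

The matrix $\alpha$ is homogeneous in each dot. So, by choosing a suitable $d$ for each of its rows and columns, the maps $\phi_d$ identify its actions on these eigenspaces for $Y=\Omega$ and $Y=\mu\Omega$. Its kernel and cokernel together make up $V_-\otimes H(\Hom(Y,\Omega))$. Letting $m\to\infty$, we get
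\[
\Po(V_-)\,\Po\Hom(\Omega,\Omega)=\Po(V_-)\,\Po\Hom(\mu\Omega,\Omega).
\]
The series $\Po(V_-)$ is nonzero and may be canceled. Lemma \ref{lem:criterion} gives $\mu\Omega\simeq\Omega$, contradicting Proposition \ref{prop:odd}.
\end{proof}

The argument depends on having many independent basepoint actions. On a knot all of them are homotopic up to sign, so a pair of mutant knots with different rational Khovanov homology would need another source of odd bands.

\end{document}
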